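\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}_f}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[A Wiener criterion for large solutions]{A Wiener criterion for large solutions, for every Keller-Osserman nonlinearity and operators with unbounded ingredients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J61, 35B44, 31B15}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition on a bounded open set in $\R^n$, $n\ge3$, for the equation $\LL[u]=f(u)$ to have a solution which blows up on the boundary. Here $f$ is any continuous nondecreasing function with $f(0)=0$ which satisfies the Keller-Osserman condition, and $\LL$ is a general operator in divergence form with measurable and unbounded coefficients. The condition is a Wiener test for a capacity which depends on $f$ but not on $\LL$. The null sets of this capacity are exactly the removable sets. Both results follow from a comparison principle between solutions of two different equations, whose constants do not depend on $f$.
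\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Overview of the new results}
Let $f\colon[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $f(0)=0$. By the classical work of Keller \cite{K} and Osserman \cite{O}, the condition
\begin{equation}\label{KO}
\int^\infty\frac{dt}{\sqrt{F(t)}}<\infty,\qquad F(t)=\int_0^tf(s)\,ds,
\end{equation}
gives a universal interior bound for solutions of $\Delta u=f(u)$. It also gives, in every smooth bounded domain, a \emph{large solution}, that is, a solution which tends to $+\infty$ at the boundary. Building on the Harnack inequality of Julin \cite{J}, Sirakov and Sobral \cite{SS} recently extended the interior part of this theory to divergence form operators with unbounded coefficients. We treat the boundary part in the same generality: \emph{in which domains does a large solution exist?}

For the linear Dirichlet problem, the analogous question is answered by Wiener's criterion and by the theorem of Littman, Stampacchia and Weinberger \cite{LSW} that regular points do not depend on the operator. For large solutions of $\Delta u=u^p$, a Wiener criterion was found by Dhersin and Le Gall \cite{DL} when $p=2$ and by Labutin \cite{La} for all $p>1$; see also Marcus and V\'eron \cite{MV2}. It involves the Bessel capacity $C_{2,p'}$, whose null sets are the removable sets by the theorem of Baras and Pierre \cite{BP}. For other nonlinearities, the published conditions we know of are only sufficient. Marcus and V\'eron \cite{MV1} showed that the classical Wiener condition suffices under \eqref{KO}, and Nguyen and V\'eron \cite{NV} gave a test with Hausdorff contents for $f(u)=e^u-1$.

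Our first result is a necessary and sufficient test for \emph{every} $f$ satisfying \eqref{KO} and \emph{every} operator of the type considered in \cite{SS}. We assume no convexity, doubling or superadditivity of $f$. Our second result characterizes removable sets in the same generality.

This cannot be achieved by adapting the proofs for powers. Those proofs detect the size of a set through the measures it carries whose Newtonian potential $v$ has $f(v)\in L^1_{\rm loc}$. In Subsection \ref{s:ex} we exhibit an $f$ satisfying \eqref{KO} for which a point carries no such measure, although the punctured ball has a large solution. We use instead a comparison principle between different operators, which is our third result.

\subsection{Precise definitions and results}
Throughout, $n\ge3$ and
\[
\LL[u]=\dv(A(x)Du+b_1(x)u)+b_2(x)\cdot Du+c(x)u .
\]
The matrix $A$ is measurable on $\R^n$ and need not be symmetric. We assume $|A|\le\Lambda$, $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$, and
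\[
b_1,b_2\in L^q_{\rm loc}(\R^n),\qquad c\in L^{q/2}_{\rm loc}(\R^n),\qquad q>n.
\]
The letters $L,L'$ denote operators of this kind without lower-order terms. Solutions, subsolutions ($\ge$) and supersolutions ($\le$) of
\begin{equation}\label{eq}
\LL[u]=f(u)
\end{equation}
are understood in the weak $H^1_{\rm loc}$ sense. In the theorems they are continuous and nonnegative. Condition \eqref{KO} is assumed in Theorems \ref{t:wiener}--\ref{t:lsw}.

Put $f_*(t)=f((t-1)_+)$. For a compact set $K$, let $U^L_K$ be the largest solution of $Lu=f_*(u)$ in $\R^n\setminus K$ which tends to zero at infinity. We define
\[
\CC(K)=\lim_{|x|\to\infty}|x|^{n-2}\,U_K^\Delta(x).
\]
This is the usual definition of capacity as a flux at infinity, with $U_K^\Delta$ in place of the equilibrium potential. It involves only $n$, $f$ and $K$.

\begin{theorem}\label{t:wiener}
Let $\Omega$ be a bounded open set. There is a solution of \eqref{eq} in $\Omega$ which tends to $+\infty$ at every $x_0\in\partial\Omega$ such that
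\begin{equation}\label{wiener}
\int_0^1\frac{\CC(\overline B_r(x_0)\setminus\Omega)}{r^{n-2}}\,\frac{dr}{r}=\infty .
\end{equation}
If \eqref{wiener} fails at $x_0\in\partial\Omega$, then $\liminf_{x\to x_0}u(x)<\infty$ for every subsolution $u$ in $\Omega$. In particular, a large solution exists if and only if \eqref{wiener} holds at every boundary point.
\end{theorem}

A compact set $K$ is \emph{removable} if, for each open set $O$, every solution of \eqref{eq} in $O\setminus K$ extends to a solution in $O$.

\begin{theorem}\label{t:rem}
A compact set $K$ is removable for \eqref{eq} if and only if $\CC(K)=0$.
\end{theorem}

Thus neither property depends on $\LL$. For instance, the criteria of Labutin and of Baras and Pierre remain valid for $\LL[u]=u^p$. We do not claim a closed formula for $\CC$ for general $f$. For points and Lipschitz graphs, its vanishing is decided by an ODE (Corollary \ref{c:ode}).

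Behind both theorems is the following nonlinear counterpart of the estimate of capacitary potentials in \cite{LSW}.

\begin{theorem}\label{t:lsw}
There is $C=C(n,\Lambda)$, independent of $f$ and $K$, such that
\[
C^{-1}\min\{U_K^\Delta,1\}\le\min\{U_K^L,1\}\le C\min\{U_K^\Delta,1\}\quad\text{in }\R^n\setminus K.
\]
Moreover, $\CC(K_1\cup K_2)\le C(n)(\CC(K_1)+\CC(K_2))$. A bi-Lipschitz map of $\R^n$ changes $\CC$ at most by a factor depending on $n$ and the bi-Lipschitz constant.
\end{theorem}

Even the case $L=2\Delta$ is not a matter of scaling, since $K$ is fixed and $f$ has no homogeneity. The truncation cannot be omitted, because for nearly linear $f$ the two solutions have different orders of magnitude. What can be compared are their level sets. For a closed set $X$, put
\[
W_X(x)=\int_0^\infty\cp(X\cap\overline B_\rho(x))\,\rho^{1-n}\,d\rho,
\]
where $\cp$ is the Newtonian capacity, normalized by $\cp\overline B_\rho=\rho^{n-2}$.

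\begin{theorem}\label{t:comp}
There are $\delta,\lambda\in(0,1/4)$, depending only on $n$ and $\Lambda$, with the following property. Let $f\ge0$ be continuous and nondecreasing, let $K$ be compact, and let $u,v\ge0$ be bounded and continuous in $\R^n$. Assume
\[
Lu\ge f(u)\ \text{ in }\R^n\setminus K,\qquad L'v\le f(v)\ \text{ in }\R^n,\qquad u\le v\ \text{ on }K.
\]
Then $W_{\{v\ge\delta u(x)\}}(x)\ge\lambda$ at every point $x$ where $f(u(x)/2)>0$.
\end{theorem}

The proof is a downward induction on the level, so no constant may be lost in a step. At level $t$ we split the integral $W$ at a multiple of the length $\sqrt{t/f(t)}$. Above that length, an inequality of Brunn-Minkowski type for the capacity shows that nothing is lost. Below it we do lose a fixed constant. We compensate by extracting from $u$ measures which live on higher level sets, have controlled absorption, and carry an arbitrarily large multiple of the flux we need.

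Section \ref{s:pre} collects standard tools. Sections \ref{s:super} and \ref{s:sub} contain the estimates for $v$ and for $u$, respectively. The theorems are proved in Section \ref{s:main}.

\section{Preliminaries}\label{s:pre}

Unless stated otherwise, the constants $c,C$ depend only on $n$ and $\Lambda$. We put $f=0$ on $(-\infty,0)$. Measures are nonnegative and compactly supported, $\|\mu\|$ is the total mass, and $N\mu(x)=\int|x-y|^{2-n}d\mu(y)$. We use freely the De Giorgi-Moser theory and quasicontinuous representatives of Sobolev functions \cite{GT,HKM,T}.

Let $G$ and $G^*$ be the Green operators of $-L$ and of its adjoint in $\R^n$. By \cite{LSW,GW}, there is $c_0=c_0(n,\Lambda)\in(0,1]$ such that
\begin{equation}\label{green}
c_0N\mu\le G\mu\le c_0^{-1}N\mu ,
\end{equation}
and the same holds for $G^*$. For a compact set $X$, let $\mu_X$ be its equilibrium measure and $P_X=N\mu_X$. With $\chi=n/(n-2)$, we recall that (see \cite{Ld,HKM})
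\begin{equation}\label{basic}
\begin{gathered}
P_X\ge c\min\{1,W_X\},\\
\cp\{N\mu\ge\tau\}\le\|\mu\|/\tau,\qquad|\{N\mu\ge\tau\}|\le C(\|\mu\|/\tau)^\chi .
\end{gathered}
\end{equation}
The balayage of the Dirac mass at $y$ onto $X$ is a measure on $X$ which depends measurably on $y$. Its mass is $P_X(y)$ and its potential is at most $|\cdot-y|^{2-n}$.

We fix closed balls $B^i=\overline B_{\rho_i}(x_i)$, $i\ge1$, with $|x_i|=10\rho_i$, which cover $\R^n\setminus\{0\}$ and are such that no point lies in more than $k_0=k_0(n)$ of the balls $5B^i$. Each interval $[\rho,2\rho]$ contains $\rho_i$ for at most $C$ indices $i$.

The first lemma uses the Whitney cube argument of \cite{MW}.

\begin{lemma}\label{l:dist}
Let $\gamma'=\int\beta_y\,d\gamma(y)$, where $\|\beta_y\|\le\vartheta$ and $N\beta_y\le|\cdot-y|^{2-n}$. Then, for $\tau>0$ and $k\ge2^{n-1}$,
\[
|\{N\gamma'>k\tau\}|\le C(\vartheta/k)^\chi\,|\{N\gamma>\tau\}|.
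\]
In particular, for every measure $\mu$ and every $k\ge1$,
\begin{equation}\label{RH}
\int_{\{N\mu>k\tau\}}N\mu\le Ck^{1-\chi}\,\tau\,|\{N\mu>\tau\}|.
\end{equation}
\end{lemma}

\begin{proof}
Since $N\gamma'\le N\gamma$, it suffices to work in a Whitney cube $Q$ of $\{N\gamma>\tau\}$. Choose $z$ with $N\gamma(z)\le\tau$ and $d\le C\operatorname{diam}Q$ with $Q\subset B_d(z)$. The part of $\gamma$ outside $B_{2d}(z)$ contributes at most $2^{n-2}\tau$ to $N\gamma'$ on $Q$. The part inside has mass at most $C\tau d^{n-2}$, so it produces a part of $\gamma'$ of mass at most $C\vartheta\tau d^{n-2}$. By \eqref{basic}, the potential of the latter exceeds $k\tau/2$ on a set of measure at most $C(\vartheta/k)^\chi|Q|$. Now sum over $Q$. For \eqref{RH}, take $\gamma'=\gamma=\mu$ and integrate in $k$.
\end{proof}

The second part of the next lemma is the interior bound of \cite{J,SS}.

\begin{lemma}\label{l:KO}
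\textup{(a)} If $0\le U\le1$ and $LU\ge\xi U$ in $B_\rho$ for a constant $\xi>0$, then $U\le C/(\xi\rho^2)$ in $B_{\rho/4}$.

\textup{(b)} If $u\ge0$ is continuous and $Lu\ge f(u)$ in $B_R(x)$, with $u(x)>0$, then $\int_{u(x)/4}^\infty F^{-1/2}\,dt\ge cR$.
\end{lemma}

\begin{proof}
Testing with a cutoff and using the Caccioppoli inequality gives $\xi\int_{B_{\rho/2}}U\le C\rho^{n-2}$. The local maximum principle then gives (a).

Let $r(t)=\sqrt{t/f(t)}$, so that $r(t)\le2\int_{t/2}^tF^{-1/2}$. Apply (a) to $(u-t)_+/(3t)$. It shows that if $u(y)\ge2t$ and $B_{Cr(t)}(y)\subset B_R(x)$, then $u\ge4t$ somewhere in $B_{Cr(t)}(y)$. We iterate this from $t=u(x)/2$. Since $u$ is locally bounded, we must have $R\le C\sum_{j\ge0}r(2^jt)$.
\end{proof}

Lower-order terms can be removed locally. In the plane this is a familiar use of positive multipliers and stream functions; see for instance \cite{Al}.

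\begin{lemma}\label{l:conj}
Each point is the center of a ball $B$ for which there are positive functions $\varphi,\psi\in C(\overline B)\cap H^1(B)$ and an operator $L$, with a possibly larger $\Lambda$, such that $\psi\LL[\varphi v]=Lv$ in $B$ for locally bounded $v\in H^1_{\rm loc}$.
\end{lemma}

\begin{proof}
In a small ball, the bilinear form $\mathcal B$ of $-\LL$ is coercive on $H^1_0$. Solving Dirichlet problems with boundary value $1$, we find positive, locally H\"older continuous $\varphi,\psi$ with $\mathcal B(\varphi,\cdot)=0=\mathcal B(\cdot,\psi)$. Put
\[
Z=\psi(AD\varphi+b_1\varphi)-\varphi(A^TD\psi-b_2\psi).
\]
For smooth $v,\xi$, one of which has compact support, subtracting $\mathcal B(\varphi,\psi v\xi)=0$ gives
\[
\mathcal B(\varphi v,\psi\xi)=\int\varphi\psi\,ADv\cdot D\xi-\xi\,Z\cdot Dv.
\]
The choice $\xi=1$ shows that $\dv Z=0$. The Caccioppoli inequality and H\"older continuity give, locally, $\int_{B_r}|Z|\le Cr^{n-1+\alpha}$ for some $\alpha>0$.

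Let $Y=\Delta^{-1}(\zeta Z)$, where the cutoff $\zeta$ equals $1$ near a smaller ball $\overline B$. The last estimate shows that $DY$ is bounded. Near $\overline B$, the field with components $Z_j-\sum_i\partial_i(\partial_iY_j-\partial_jY_i)=\partial_j\dv Y$ is harmonic and divergence free. By the Poincar\'e lemma, $Z_j=\sum_i\partial_iS_{ij}$ in $B$ with $S$ bounded and antisymmetric. Take for $L$ the matrix $\varphi\psi A+S$, extended by the identity, and conclude by approximation.
\end{proof}

We may multiply $\varphi$ and $\psi$ by constants. If $\varphi,\psi\ge1$, a subsolution $u$ of \eqref{eq} gives $Lv\ge f(v)$ for $v=u/\varphi$. If $\varphi,\psi\le1$, a supersolution gives $Lv\le f(v)$.

In Sections \ref{s:super} and \ref{s:sub} we assume only that $f\ge0$ is continuous and nondecreasing on $[0,\infty)$ and that $f(1)=1$. For a parameter $H\ge8c_0^{-2}$, we set
\begin{equation}\label{g}
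g(t)=\frac{f(t)}{2k_0}\min\Big\{1,\Big(\frac tH-1\Big)_+\Big\},\qquad
\Psi(t)=\int_0^\infty\Big(\frac t\tau-1\Big)_+dg(\tau).
\end{equation}
Both functions vanish on $[0,H]$, and $\Psi$ is convex and $C^1$. Also,
\begin{equation}\label{fg}
g(t)\le\Psi(2t),\qquad f(t)\le1+2k_0\,g(2Ht).
\end{equation}

\section{Capacity estimates for supersolutions}\label{s:super}

In this section $0<\delta\le1/H$, the function $v\ge0$ is continuous, and
\begin{equation}\label{v}
Lv\le\delta^{-1}f(\delta v)\quad\text{in }\R^n.
\end{equation}
We write $E_t=\{v\ge t\}$ and bound the capacity of $E_2$ from below in terms of higher level sets.

\begin{lemma}\label{l:low}
If $N\mu\le v$ on $\supp\mu$, then
\[
v\ge c_0^2N\mu-1-c_0^{-1}N\sigma,\qquad\text{where }\sigma=\delta^{-1}f(\delta N\mu)\one_{\{N\mu>1\}}.
\]
\end{lemma}

\begin{proof}
The potential $N\mu$ is bounded, so $\mu$ has finite energy. The function $\psi=(c_0G\mu-v-1-G\sigma)_+$ has compact support and vanishes on $\supp\mu$. On $\{\psi>0\}$ we have $N\mu>v+1$, and hence $\delta^{-1}f(\delta v)\le\sigma$. Testing with $\psi$ gives $\int AD\psi\cdot D\psi\le0$, so $\psi=0$.
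\end{proof}

The next lemma is a rough Brunn-Minkowski inequality for arbitrary compact sets. It is related to Borell's inequality for convex sets \cite{Bo} and to the monotonicity formulas in \cite{AM}.

\begin{lemma}\label{l:BM}
Let $X\subset X^+$ be compact, $\cp X=R^{n-2}>0$, and $a>0$. Assume that $\{P_Z>1/2\}\subset X^+$ for every compact $Z\subset X$ with $\operatorname{diam}Z\le a$. Then
\[
\cp X^+\ge(1+c_1\min\{1,a/R\})\cp X,\qquad c_1=c_1(n)>0.
\]
\end{lemma}

\begin{proof}
After decreasing $a$ and rescaling, we may assume $a=\sqrt n\le R$. Let $\mathcal D(w_1,w_2)=c_n\int Dw_1\cdot Dw_2$, normalized so that $\mathcal D(N\mu,w)=\int w\,d\mu$, and write $\mathcal D(w)=\mathcal D(w,w)$. Put
\[
P=P_X,\qquad e=1-P,\qquad\bar e(x)=\fint_{B_2(x)}e,\qquad\Xi=\int\bar e\,d\mu_X .
\]
The function $e$ is subharmonic and vanishes quasi-everywhere (q.e.) on $X$.

\emph{Step 1: $\Xi\ge cR^{n-3}$.} For $z\in B_2$, let
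\[
q_z=(e(\cdot+z)-e)_+=P-\min\{P,P(\cdot+z)\}.
\]
The minimum is superharmonic, and $Pe\ge0$ vanishes q.e.\ on $X$. Hence
\[
0\ge\mathcal D(q_z,Pe)=2c_n\int q_z|De|^2-\int e(\cdot+z)\,d\mu_X .
\]
Let $o(x)=\sup_{B_1(x)}e-e(x)$. The mean value inequality for $(e-e(x))_+$ gives $\fint_{B_2}q_z(x)\,dz\ge2^{-n}o(x)$. Therefore $\int o\,|De|^2\le C\Xi$.

For $0<\vartheta<1/4$, consider $T=\{e<1/2,\ o\le\vartheta/R\}$. Cover $T$ by balls $B_{1/4}(y_j)$, $y_j\in T$, such that the balls $B_{1/8}(y_j)$ are disjoint. These lie in $\{P\ge1/4\}$, so by \eqref{basic} there are at most $CR^n$ of them. Let $k_j=\sup_{B_{1/2}(y_j)}e$. On $T\cap B_{1/4}(y_j)$ we have $e\ge k_j-\vartheta/R$. The Caccioppoli inequality for $(e-k_j+\vartheta/R)_+$, summed over $j$, gives $\int_T|De|^2\le C\vartheta^2R^{n-2}$.

On the other hand, $c_n\int_{\{e<1/2\}}|De|^2=R^{n-2}/2$. For a small $\vartheta=\vartheta(n)$, at least half of this energy lies where $o>\vartheta/R$. This proves Step 1.

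\emph{Step 2: $\cp X^+-\cp X\ge c\,\Xi$.} Let $Y=\bar e-e$. In Fourier variables, $\widehat Y=m\widehat P$ with $0\le m(\xi)\le C\min\{1,|\xi|^2\}$. Thus $\|Y\|_{H^1}^2\le C\mathcal D(P,Y)=C\Xi$.

For a closed unit lattice cube $Q$ and an integer $j\le0$, put $Z_{Q,j}=X\cap Q\cap\{\bar e\ge2^j\}$. Then $Y\ge2^j$ q.e.\ on $Z_{Q,j}$. Maz'ya's inequality \cite{Ma} states that $\sum_j4^j\cp\{|w|\ge2^j\}\le C\mathcal D(w)$. Applying it to $Y$ times a cutoff around each $Q$, we get $\sum_{Q,j}4^j\cp Z_{Q,j}\le C\Xi$. Consequently
\[
\psi=\sup_{Q,j}2^{j+1}(2P_{Z_{Q,j}}-1)_+
\]
satisfies $\mathcal D(\psi)\le C\Xi$. Moreover, $\psi\ge\bar e$ q.e.\ on $X$, and $\psi=0$ outside $X^+$. Since $DP_{X^+}=0$ a.e.\ on $X^+$,
\[
\Xi\le\int\psi\,d\mu_X=\mathcal D(P-P_{X^+},\psi)\le(\cp X^+-\cp X)^{1/2}(C\Xi)^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:far}
There is $a=a(n,\Lambda,H,\delta)\in(0,1/2]$ such that, if $X\subset E_H\cap\overline B_\rho(y)$ is compact and $\cp X=R^{n-2}>0$, then
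\[
\cp\big(E_2\cap\overline B_{\rho+2\min\{a,R\}}(y)\big)\ge(1+c_1\min\{1,a/R\})\cp X.
\]
\end{proposition}

\begin{proof}
Let $Z\subset X$ be compact with $\operatorname{diam}Z\le a$, and apply Lemma \ref{l:low} to $\mu=H\mu_Z$. Then $\sigma\le1/\delta$, and $\sigma$ is supported in a ball of radius $C(H)a$. Hence $N\sigma\le c_0$ if $a$ is small. So $v\ge c_0^2H/2-2\ge2$ on $\{P_Z>1/2\}$. This set lies within distance $(2\cp Z)^{1/(n-2)}\le2\min\{a,R\}$ of $Z$. Lemma \ref{l:BM} gives the result.
\end{proof}

\begin{proposition}\label{p:near}
Let $M_0\ge1$, $0<\eps\le1$ and $\delta\le2^{-n-1}\eps/H$. There is $\vartheta_0>0$, depending only on $n,\Lambda,\delta,M_0$, with the following property. Let $\rho\le M_0$, let $\pi$ be a measure on $\overline B_\rho$ with $N\pi\le1$, and let $\tilde u\ge H$ be a continuous function on $\supp\pi$. Assume that $\gamma=\tilde u\,\pi$ satisfies
\[
\int\Psi(\eps N\gamma)\,dx\le\|\gamma\|\le M_0\rho^{n-2},
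\]
and that, for some $\vartheta\in(0,\vartheta_0]$,
\[
P_{E_{\tilde u(y)}\cap\overline B_\rho}(y)\ge\vartheta\qquad\text{for all }y\in\supp\pi .
\]
Then $\cp(E_2\cap\overline B_{2\rho})\ge c\,\vartheta\|\gamma\|$, where $c=c(n,\Lambda)$.
\end{proposition}

\begin{proof}
Let $t(y)$ be the power of $2$ in $(\tilde u(y)/2,\tilde u(y)]$. Let $\beta_y$ be the balayage of the Dirac mass at $y$ onto $E_{t(y)}\cap\overline B_\rho$, multiplied by the factor which makes its mass equal to $\vartheta$. This factor is at most $1$. Put $\pi'=\int\beta_y\,d\pi$ and $\gamma'=\int\beta_y\,d\gamma$. Then $N\pi'\le1$, $\|\gamma'\|=\vartheta\|\gamma\|$ and $\gamma'\le2v\,\pi'$. Hence
\[
\gamma'(\{N\gamma'>4v\})\le\frac12\int N\gamma'\,d\pi'=\frac12\int N\pi'\,d\gamma'\le\frac12\|\gamma'\|.
\]
Let $\mu$ be the restriction of $\gamma'/4$ to the closed set $\{N\gamma'\le4v\}$. Then $\|\mu\|\ge\vartheta\|\gamma\|/8$ and $\supp\mu\subset E_2$, and Lemma \ref{l:low} applies to $\mu$. By \eqref{fg}, \eqref{basic} and Lemma \ref{l:dist},
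\begin{align*}
\delta\|\sigma\|&\le|\{N\gamma'>1\}|+2k_0\int g(2^{-n}\eps N\gamma')\\
&\le C(\vartheta\|\gamma\|)^\chi+C\vartheta^\chi\int g(\eps N\gamma/2)\le C(M_0)\,\vartheta^\chi\|\gamma\|.
\end{align*}

The compact set $Y=\{N\mu\ge4c_0^{-2}\}\cup\supp\mu$ lies in $\overline B_{2\rho}$ if $\vartheta_0$ is small. Outside $Y$ we have $N\mu\le4c_0^{-2}P_Y$, so $\cp Y\ge c_0^2\|\mu\|/4$. By Lemma \ref{l:low}, $Y\subset E_2\cup\{N\sigma\ge c_0\}$. Therefore
\[
\cp(E_2\cap\overline B_{2\rho})\ge c_0^2\vartheta\|\gamma\|/32-\|\sigma\|/c_0 .
\]
Since $\chi>1$, the last term is at most half of the preceding one for small $\vartheta_0$.
\end{proof}

\section{Estimates for subsolutions}\label{s:sub}

We begin with a linear statement. For a bounded, compactly supported $V\ge0$, let $G_V$ and $G_V^*$ be the Green operators of $-L+V$ and $-L^*+V$. The gauge function
\[
h=1-G_V^*V=1-G^*(Vh)
\]
is continuous, takes values in $[0,1]$, and solves $L^*h=Vh$. It is the probability that the associated diffusion survives killing at rate $V$.

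\begin{lemma}\label{l:gauge}
If $h\ge\kappa>0$ on $\supp\mu$, then, with $C_\kappa=C(n,\Lambda,\kappa)$,
\[
\int(N\mu-\tau)_+\,dx\le C_\kappa\,\tau\,|\{G_V\mu>\tau/C_\kappa\}|\qquad\text{for all }\tau>0.
\]
\end{lemma}

\begin{proof}
Write $z=G_V\mu$. In the first two steps we assume $0\in\supp\mu$.

\emph{Step 1: one scale.} Let $y\in\supp\mu$, and let $e$ solve $L^*e=\xi e$ in $B_\rho(y)$ with boundary value $1$. By Lemma \ref{l:KO}(a), $e(y)\le\kappa/2$ for $\xi=C/(\kappa\rho^2)$. Since $(-L^*+V)(h-e)\le\xi$, comparison gives $\xi\,G_V^*\one_{B_\rho(y)}(y)\ge\kappa/2$. Integrating over $y\in B_\rho$ with respect to $\mu$, we get
\begin{equation}\label{one}
\rho^{2-n}\mu(B_\rho)\le C_\kappa\fint_{B_{2\rho}}z .
\end{equation}

\emph{Step 2: a range of scales with little absorption.} Let $\varpi=Vh\,dx$. We claim that there is $\vartheta=\vartheta(n,\Lambda,\kappa)>0$ such that, if $r_1\le\vartheta r_2$ and $\int_{r_1}^{4r_2}\varpi(B_\rho)\rho^{1-n}d\rho\le\vartheta$, then
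\begin{equation}\label{run}
\int_{r_1}^{\vartheta r_2}\mu(B_\rho)\rho^{1-n}\,d\rho\le C_\kappa\fint_{B_{r_1}}z .
\end{equation}
Put $V_1=V\one_{B_{r_2}}$ and $\varpi_1=\varpi|_{B_{2r_2}}$. The function $h+G^*\varpi_1$ is nonnegative and $L^*$-harmonic in $B_{2r_2}$, and is at least $\kappa$ at $0$. By Harnack's inequality and \eqref{green}, $h+G\varpi_1\ge c\kappa$ in $B_{r_2}$. Thus $(-L+V_1)G\varpi_1\ge c\kappa V_1$, and so $G_{V_1}V_1\le C\kappa^{-1}G\varpi_1$.

Let $\beta$ be the normalized Lebesgue measure on $B_{r_1}$, and let $\psi=G^*_{V_1}\beta$. Then $\psi=G^*\beta-G^*\sigma$ with $\sigma=V_1\psi$, and
\[
\|\sigma\|=\int G_{V_1}V_1\,d\beta\le\frac C\kappa\int\max\{r_1,|x|\}^{2-n}d\varpi_1\le\frac{C\vartheta}\kappa .
\]
Take $y\in\supp\mu$ with $d=\max\{r_1,|y|\}\le\vartheta r_2$. Let $k$ be the $L^*$-harmonic function in $B_d(y)\subset B_{r_2}$ with boundary values $G^*\sigma$. Then $0\le k\le G^*\sigma$, so Harnack's inequality gives $k(y)\le C\|\sigma\|d^{2-n}$. For small $c$, the function $cd^{2-n}h-k$ is a subsolution for $-L^*+V$ in $B_d(y)$ which lies below $\psi$ on the boundary. Hence
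\[
\psi(y)\ge(c\kappa-C\vartheta/\kappa)\,d^{2-n}.
\]
Finally, $\psi-G_V^*\beta\le Cr_2^{2-n}$ in $B_{r_2}$, by the maximum principle. For small $\vartheta$ we obtain $G_V^*\beta(y)\ge c\kappa d^{2-n}$. Integrating with respect to $\mu$ gives \eqref{run}.

\emph{Step 3.} Given $x$, translate so that $0$ is a nearest point of $\supp\mu$ to $x$. Then $N\mu(x)\le C\int_{|x|}^\infty\mu(B_\rho)\rho^{1-n}d\rho$. Since $G^*\varpi\le1$, we have $\int_0^\infty\varpi(B_\rho)\rho^{1-n}d\rho\le C$. So any compact subinterval of $(|x|,\infty)$ splits into at most $C/\vartheta$ intervals $[r_1,4r_2]$, on each of which the last integral is at most $\vartheta$. On each interval we use \eqref{run} for $\rho\le\vartheta r_2$ and \eqref{one} for the remaining $\rho$. This yields
\[
N\mu\le C_\kappa\mathcal Mz,
\]
where $\mathcal M$ is the Hardy-Littlewood maximal operator. Its weak type inequality, the bound $z\le CN\mu$ and \eqref{RH} give, for $k\ge1$,
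\begin{align*}
|\{N\mu>\tau\}|&\le\frac{C_\kappa}\tau\int_{\{z>\tau/C_\kappa\}}z\\
&\le C_\kappa k\,|\{z>\tau/C_\kappa\}|+C_\kappa k^{1-\chi}|\{N\mu>\tau\}|.
\end{align*}
We absorb the last term by taking $k$ large, and conclude by \eqref{RH} with $k=1$.
\end{proof}

The next lemma produces supersolutions most of whose flux is absorbed. Its last step is a duality argument in the spirit of \cite{BP}.

\begin{lemma}\label{l:core}
For each $\eta>0$ there is $\eps_0=\eps_0(n,\Lambda,\eta)>0$ such that the following holds for $\eps\le\eps_0$. Let $\gamma$ be a measure with bounded potential, and put
\[
\omega=\eps\Psi'(\eps N\gamma),\qquad S=\{N\omega\ge1/2\},\qquad O=\{G^*\omega>c_0/4\}.
\]
Let $\beta$ be a measure with bounded density. Assume $\int\omega\,N\gamma\le\Gamma$ and $\|\beta\|\le\Gamma$. Then there are a measure $\nu$ on $\partial O$ with $\|\nu\|\le2\Gamma$ and nonnegative functions $z,w\in H^1_{\rm loc}(\R^n)$ such that
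\begin{enumerate}
\item $z=G\nu-G(g(z))$ and $m:=\|\nu\|-\int g(z)\le\eta\Gamma$;
\item $Lw\le g(w)$ outside $S$, $w\ge G\beta$ q.e.\ on $S$, and $w=z$ outside $\overline O$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\omega$ is bounded with compact support. So $S$ is a compact subset of the bounded open set $O$. Let $p$ be $L$-harmonic in $O\setminus S$, equal to $G\beta$ on $S$, and equal to $0$ outside $O$, in the Sobolev sense. Then $0\le p\le G\beta$. Outside $S$, $Lp=\nu$ is a measure on $\partial O$. Its potential is bounded, because $G\nu+p$ is $L$-harmonic near $\partial O$.

Let $\psi=\min\{G^*\omega,c_0/2\}$, a supersolution for $L^*$. The function $c_0/2-\psi$ vanishes on $S$ and equals $c_0/4$ on $\partial O$. Using it as a test function, we find
\[
\frac{c_0}4\|\nu\|=\int ADp\cdot D\psi\le\int AD(G\beta)\cdot D\psi=\int\psi\,d\beta\le\frac{c_0}2\Gamma .
\]
Let $z$ be the solution of $-Lz+g(z)=\nu$ with $0\le z\le G\nu$. Then $w=z+p$ has the properties in (2).

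To estimate $m$, put $V=g(z)/z$, with $V=0$ where $z=0$. Then $z=G_V\nu$ and $m=\int h\,d\nu$. Let $\kappa=\eta/4$, and let $\mu$ be the restriction of $\nu$ to $\{h\ge\kappa\}$. Thus $m\le\eta\Gamma/2+\|\mu\|$. Since $G_V\mu\le z$, Lemma \ref{l:gauge} and \eqref{g} give
\[
\int\Psi(N\mu/C_\kappa)\le C_\kappa\int_0^\infty|\{z>\tau\}|\,dg(\tau)=C_\kappa\int g(z)\le2C_\kappa\Gamma .
\]
On $\partial O$ we have $N\omega\ge c_0^2/4$. By convexity, $\Psi'(s)t\le\Psi(t)+s\Psi'(s)$. Therefore
\[
\frac{c_0^2}4\|\mu\|\le\int\omega\,N\mu\le\eps C_\kappa\int\big(\Psi(N\mu/C_\kappa)+\omega\,N\gamma\big)\le\eps C_\kappa(2C_\kappa+1)\Gamma .
\]
For small $\eps$ this gives $\|\mu\|\le\eta\Gamma/2$.
\end{proof}

\begin{proposition}\label{p:stage}
For each $\Theta\ge1$ there are $H\ge8c_0^{-2}$, $\ell\ge1$ and $\eta,\eps\in(0,1)$, depending only on $n,\Lambda,\Theta$, with the following property. Let $0\le u\le\tilde u$ be bounded and continuous in $\R^n$, and let $K$ be compact. Assume
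\[
Lu\ge f(u)\ \text{ in }\R^n\setminus K,\qquad u\le\eta\tilde u\ \text{ on }K,\qquad u(0)=\tilde u(0)=2 .
\]
Then there are finitely many measures $\pi_i$ on $X_i=B^i\cap\overline B_\ell\cap\{\tilde u\ge H\}$ with $N\pi_i\le1$, such that $\gamma_i=\tilde u\,\pi_i$ satisfy
\[
\int\Psi(\eps N\gamma_i)\le\|\gamma_i\|,\qquad\sum_i\|\gamma_i\|\rho_i^{2-n}=\Theta .
\]
\end{proposition}

\begin{proof}
We choose $H$ to be a large multiple of $\Theta$, then $\ell$ large and $\eta$ small, and finally $\eps$ small. Only finitely many $X_i$ are nonempty, and we consider only these.

\emph{Step 1: the measures.} Among the measures $\pi$ on $X_i$ with $N\pi\le1$, let $\pi_i$ maximize
\[
\int\tilde u\,d\pi-\int\Psi(\eps N(\tilde u\pi))\,dx .
\]
A maximizer exists, since this class is weakly compact and the functional is upper semicontinuous. Put $\omega_i=\eps\Psi'(\eps N\gamma_i)$. The class is convex, so the first variation gives
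\begin{equation}\label{EL}
\int\tilde u\,(1-N\omega_i)\,d\pi\le\|\gamma_i\|-\int\omega_i\,N\gamma_i
\end{equation}
for every competitor $\pi$. Taking $\pi=0$ and using $\Psi(t)\le t\Psi'(t)$, we get
\[
\int\Psi(\eps N\gamma_i)\le\int\omega_i\,N\gamma_i\le\|\gamma_i\|.
\]
If $\sum\|\gamma_i\|\rho_i^{2-n}\ge\Theta$, we multiply all the $\pi_i$ by a common factor at most $1$, and we are done by the convexity of $\Psi$. Otherwise there are $\Gamma_i>\|\gamma_i\|$ with $\sum\Gamma_i\rho_i^{2-n}<\Theta$. We show that this is impossible.

\emph{Step 2: a majorant of $\tilde u$.} Let $Z_i=X_i\cap\{N\omega_i\le1/2\}$. By \eqref{EL},
\begin{equation}\label{dual}
\int\tilde u\,d\pi\le2\Gamma_i\sup N\pi\qquad\text{for every measure $\pi$ on }Z_i .
\end{equation}
Consider the measures $\beta$ on $2B^i$ with bounded density and mass $3\Gamma_i$. One of them satisfies $N\beta>\tilde u$ on $Z_i$. Indeed, if not, the Hahn-Banach theorem in $C(Z_i)$ gives a probability measure $\pi$ on $Z_i$ such that $\int N\pi\,d\beta\le\int\tilde u\,d\pi$ for all these $\beta$. Then $3\Gamma_i\sup N\pi\le\int\tilde u\,d\pi<\infty$, which contradicts \eqref{dual}.

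We thus have measures $\beta_i$ on $2B^i$, with bounded density, such that $\|\beta_i\|\le C\Gamma_i$ and $G\beta_i\ge\tilde u$ on $Z_i$. Set
\[
Q=\sum_iG\beta_i,\qquad S_i=\{N\omega_i\ge1/2\},\qquad\Omega_0=B_\ell\setminus\bigcup_iS_i .
\]
Every point of $\overline\Omega_0$ at which $\tilde u\ge H$ belongs to some $Z_j$. Hence
\begin{equation}\label{Q}
\tilde u\le H+Q\ \text{ on }\overline\Omega_0,\qquad Q(0)+\fint_{B_\ell}Q\le C\Theta .
\end{equation}

\emph{Step 3: barriers on the sets $S_i$.} The function $\omega_i$ vanishes where $\eps N\gamma_i\le H$. So it is supported in $2B^i$, and $\|\omega_i\|\le\eps\Gamma_i/H$. Consequently, for small $\eps$, the set $O$ associated with $\gamma_i$ in Lemma \ref{l:core} lies in $3B^i$. Put
\[
\beta_i^*=2Hc_0^{-1}\omega_i+\sum_{j:\,B^j\cap3B^i\ne\emptyset}\beta_j,\qquad\Gamma_i^*=\Gamma_i+\|\beta_i^*\|.
\]
Then $u\le G\beta_i^*$ on $S_i\cap\overline\Omega_0$, and $\sum\Gamma_i^*\rho_i^{2-n}\le C\Theta$. Let $z_i,w_i,m_i$ be given by Lemma \ref{l:core} for $\gamma_i,\beta_i^*,\Gamma_i^*$. Outside $4B^i$ we have $w_i=z_i\le C\Theta\le H$. In that region $g(w_i)=0$ and $z_i$ is $L$-harmonic.

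We claim that
\begin{equation}\label{w0}
w_i(0)\le Cm_i\rho_i^{2-n}\le C\eta\,\Gamma_i^*\rho_i^{2-n}.
\end{equation}
Let $\tau$ be the minimum of $z_i$ on $\partial(10B^i)$, a sphere which contains $0$. By Harnack's inequality $z_i(0)\le C\tau$, so we may assume $\tau>0$. The function equal to $\tau$ in $10B^i$ and to $\min\{z_i,\tau\}$ outside is an $L$-supersolution which coincides with $z_i$ near infinity. It is therefore the Green potential of a measure of mass $m_i$. Averaging it over $10B^i$ gives $\tau\le Cm_i\rho_i^{2-n}$, which proves \eqref{w0}.

\emph{Step 4: the contradiction.} Let $w=1+\eta Q+\sum w_i$. For small $\eta$ we have $\eta H<1$ and, by \eqref{Q} and \eqref{w0}, $w(0)\le3/2$. Then $u<1+\eta Q$ on $K\cap\overline\Omega_0$, and $u<w$ q.e.\ on $\partial\Omega_0\cap B_\ell$. So the function $U$ which equals $(u-w)_+$ in $\Omega_0\setminus K$ and $0$ elsewhere belongs to $H^1_{\rm loc}(B_\ell)$.

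Where $U>0$ we have $u>1$, and at most $k_0$ of the terms $g(w_i)$ are nonzero. Hence
\[
f(u)-\sum_ig(w_i)\ge f(u)/2\ge1/2
\]
there. By Kato's inequality, $LU\ge\frac12\one_{\{U>0\}}$ in $B_\ell$. By \eqref{Q} and the local maximum principle, $U\le CH$ in $B_{\ell/2}$. Lemma \ref{l:KO}(a) then gives $U\le CH^2\ell^{-2}$ near $0$. But $U$ is continuous near $0$ and $U(0)\ge1/2$. This is impossible for large $\ell$.
\end{proof}

\section{Proof of the main results}\label{s:main}

\subsection{Proof of the comparison principle}

\begin{proof}[Proof of Theorem \ref{t:comp}]
The constant $\Theta=\Theta(n,\Lambda)$ will be fixed at the end. Take $H,\ell,\eta,\eps$ from Proposition \ref{p:stage}, put $\delta=\min\{\eta/2,2^{-n-1}\eps/H\}$, and take $a$ from Proposition \ref{p:far}. The constant $\lambda$ is small in terms of all of these. The constants $c,C$ below do not depend on $\Theta$.

Define
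\[
\tilde u=\max\big\{u,\ \eta^{-1}\min\{v,\sup u\}\big\}.
\]
Then $u\le\eta\tilde u$ on $K$. It suffices to prove that
\begin{equation}\label{claim}
W_{\{v\ge\delta\tilde u(y)\}}(y)\ge\lambda\qquad\text{whenever }f(\tilde u(y)/2)>0 .
\end{equation}
If $\tilde u(y)\ne u(y)$, then $v(y)>\delta\tilde u(y)$ and the left-hand side is infinite.

Suppose \eqref{claim} fails somewhere. Choose a point $x$ of failure at which $\tilde u$ exceeds half of its supremum over all points of failure. Let $t=u(x)/2$ and $r=\sqrt{t/f(t)}$. We replace $u,\tilde u,v,f$ by
\[
\frac{u(x+r\,\cdot)}t,\qquad\frac{\tilde u(x+r\,\cdot)}t,\qquad\frac{v(x+r\,\cdot)}{\delta t},\qquad\frac{f(t\,\cdot)}{f(t)} .
\]
Now $f(1)=1$, Proposition \ref{p:stage} applies to $u$, and $v$ satisfies \eqref{v} for the rescaled operator $L'$. Since $W$ is invariant under dilations,
\begin{equation}\label{ind}
W_{E_2}(0)<\lambda,\qquad W_{E_{\tilde u(y)}}(y)\ge\lambda\quad\text{whenever }\tilde u(y)\ge H .
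\end{equation}
For a small $\kappa=\kappa(n)$, put
\[
\rho_*=100\,\ell/\kappa,\qquad b=\int_0^{\rho_*}\cp(E_2\cap\overline B_\rho)\rho^{1-n}\,d\rho .
\]

\emph{Large scales.} Fix $y$ with $|y|\le\ell$ and $\tilde u(y)\ge H$. Write
\[
R(\rho)^{n-2}=\cp(E_{\tilde u(y)}\cap\overline B_\rho(y)),
\]
and let $\rho\ge|y|/\kappa$. The set in question lies in $E_2\cap\overline B_{2\rho}$, so \eqref{ind} gives $R(\rho)\le C\lambda^{1/(n-2)}\rho\le\kappa\rho/2$. Put $\rho'=\rho+|y|+\min\{\kappa\rho,1\}$. By Proposition \ref{p:far},
\[
\cp(E_2\cap\overline B_{\rho'})\ge\big(1+c_1\min\{1,a/R(\rho)\}\big)R(\rho)^{n-2}.
\]
On the other hand, for small $\kappa$ and $\lambda$,
\[
(\rho'/\rho)^{n-1}\le1+C(n)\min\{\kappa,\ell/\rho\}\le1+\tfrac12c_1\min\{1,a/R(\rho)\}.
\]
It follows that
\[
R(\rho)^{n-2}\rho^{1-n}\le\cp(E_2\cap\overline B_{\rho'})(\rho')^{1-n}.
\]
If $\rho'\le\rho_*$, then $R(\rho)\le a$ for small $\lambda$. In that case the right-hand side may be multiplied by $1-c_2$, where $c_2=c_1/(2+2c_1)$. Since $d\rho'/d\rho\ge1$, integration gives
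\[
\int_{|y|/\kappa}^\infty R(\rho)^{n-2}\rho^{1-n}\,d\rho\le W_{E_2}(0)-c_2b .
\]
By \eqref{ind}, therefore,
\begin{equation}\label{local}
\int_0^{|y|/\kappa}R(\rho)^{n-2}\rho^{1-n}\,d\rho\ge\lambda':=\lambda-W_{E_2}(0)+c_2b .
\end{equation}
Note that $c_2b<\lambda'\le\lambda$, and that $\lambda'$ does not depend on $y$.

\emph{Small scales.} Let $\pi_i,\gamma_i$ be the measures of Proposition \ref{p:stage}, and put $r_i=22\rho_i/\kappa$. Then $4r_i\le\rho_*$, and $\overline B_{|y|/\kappa}(y)\subset\overline B_{r_i}$ for $y\in\supp\pi_i$. By \eqref{local} and \eqref{basic}, Proposition \ref{p:near} applies in $\overline B_{r_i}$ with $\vartheta=c\lambda'$ and $M_0=\rho_*+\Theta$, if $\lambda$ is small. It gives
\[
\cp(E_2\cap\overline B_{2r_i})\ge c\lambda'\|\gamma_i\|.
\]
The intervals $[2r_i,4r_i]$ have bounded overlap. Hence
\[
b\ge c_3\lambda'\sum_i\|\gamma_i\|\rho_i^{2-n}=c_3\Theta\lambda'>c_2c_3\Theta\,b,
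\]
with $c_3=c_3(n,\Lambda)$. Choosing $\Theta\ge1/(c_2c_3)$ gives a contradiction.
\end{proof}

\subsection{Comparison of maximal solutions}

From now on $f(0)=0$ and \eqref{KO} holds. Call a compact set \emph{regular} if it has positive lower Lebesgue density at each of its points. The closed $s$-neighborhood $K^s$ of a compact set $K$ is regular.

For regular $K$ and $M\ge0$, let $u[L,K,M]$ be the solution of $Lu=f_*(u)$ outside $K$ which equals $M$ on $K$ and vanishes at infinity. It is continuous and takes values in $[0,M]$. It is a supersolution in all of $\R^n$, as one sees by testing with $\min\{\xi,k(M-u)\}$, $\xi\ge0$, and letting $k\to\infty$. Write
\[
m(K,M)=\lim_{|x|\to\infty}|x|^{n-2}u[\Delta,K,M](x).
\]
By comparison, $0\le u[\Delta,K,M']-u[\Delta,K,M]\le(M'-M)P_K$ for $M'\ge M$. So $m$ is continuous and nondecreasing in $M$. Comparison and Lemma \ref{l:KO}(b) also show that, for every compact $K$,
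\begin{equation}\label{limit}
U_K^L=\lim_{s\to0}\lim_{M\to\infty}u[L,K^s,M],\qquad\CC(K)=\lim_{s\to0}\lim_{M\to\infty}m(K^s,M).
\end{equation}
The inner limits are increasing and the outer ones are decreasing. In particular, $\CC$ is finite and monotone, and $\CC\ge\cp$.

\begin{proposition}\label{p:barrier}
Let $K\subset\overline B_\rho$ be regular and $M\ge0$. There is a measure $\nu$ of mass $m(K,M)$ such that $N\nu=\min\{u[\Delta,K,M],1\}$ and, for every $L$,
\[
C^{-1}N\nu\le\min\{u[L,K,M],1\}\le CN\nu .
\]
If $m(K,M)\le c(n)\rho^{n-2}$, then $\nu$ is supported in $\overline B_{2\rho}$.
\end{proposition}

\begin{proof}
Let $u=u[L,K,M]$ and $v=u[L',K,M]$. Put $t_0=\sup\{t:f_*(t)=0\}\ge1$ and $T=4t_0$. The function $\min\{v,t_0\}$ is an $L'$-supersolution. By \eqref{green} and comparison,
\[
\min\{v,t_0\}\ge c\,\tau P_{\{v\ge\tau\}}\qquad\text{for }0<\tau\le t_0 .
\]
If $M\le T$, then $u\le CMP_K\le C\min\{v,t_0\}$. If $M>T$, put $X=\{v\ge\delta T\}$. Theorem \ref{t:comp}, applied with $f_*$, and \eqref{basic} give $P_X\ge c\lambda$ on $\{u\ge T\}$. Outside this set $Lu\ge0$, so
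\[
\min\{u,T\}\le CTP_X\le C\min\{v,t_0\}.
\]
In both cases $\min\{u,1\}\le C\min\{v,1\}$, and the roles of $L$ and $L'$ can be exchanged.

For $L=\Delta$, the function $\min\{u,1\}$ is the potential of a measure $\nu$ on $K\cup\{u\ge1\}$, of mass $m(K,M)$. Suppose $u(x)\ge1$ with $|x|>2\rho$. Julin's inequality (\cite{J}, see also \cite[Theorem 2]{SS}) states, after scaling, that
\[
\int_{\inf u}^{\sup u}\frac{dt}{\rho\sqrt{F_*(t)}+t}\le C(n),
\]
where the extrema are taken over $B_{\rho/2}(x)$ and $F_*(t)=\int_0^tf_*$. Since $F_*=0$ on $[0,1]$, we get $N\nu\ge c$ in $B_{\rho/2}(x)$. This forces $\|\nu\|\ge c\rho^{n-2}$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lsw}]
The first assertion follows from Proposition \ref{p:barrier} and \eqref{limit}.

Next, $f_*(t_1)+f_*(t_2)\le2f_*(t_1+t_2)$. So the sum of the functions $u[2\Delta,K_i^s,M]$, $i=1,2$, is a supersolution of $\Delta u=f_*(u)$, and it dominates $u[\Delta,(K_1\cup K_2)^s,M]$. This gives the second assertion.

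Finally, a bi-Lipschitz change of variables turns $\Delta u=f_*(u)$ into $Lu=J(x)f_*(u)$, with $k^{-1}\le J\le k$ for some $k$. The transform of $u[\Delta,K^s,M]$ therefore lies between the corresponding solutions for $L/k$ and $kL$. Proposition \ref{p:barrier} applies to both.
\end{proof}

\subsection{Proof of the Wiener criterion}

\begin{proof}[Proof of Theorem \ref{t:wiener}]
We take $x_0=0$ and write $\mathfrak c(r)=\CC(\overline B_r\setminus\Omega)$. Constants may now depend on $\LL$.

\emph{Necessity.} Assume that \eqref{wiener} fails. By Lemma \ref{l:conj}, we may suppose that $Lu\ge f(u)$ in $\Omega\cap B_{2R}$, with $R$ as small as we wish. For $0<r<R/2$, consider the ball $B^0=\overline B_r$, with $\rho_0=r$, together with those balls $B^i$ which meet $\overline B_R\setminus B_r$. Let $K_i=B^i\setminus\Omega$. Given a small $\vartheta>0$, we can fix $R$, independently of $r$, so that
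\[
\sum_i\CC(K_i)\rho_i^{2-n}\le C\int_0^{4R}\mathfrak c(\rho)\rho^{1-n}\,d\rho<\vartheta .
\]
By \eqref{limit}, for small $s$ we have $K_i^s\subset2B^i$ and $\sum m(K_i^s,M)\rho_i^{2-n}<\vartheta$ for all $M$.

Let $k=k_0+2$ and $w_i=u[kL,K_i^s,M]$, where $M\ge1$. By Proposition \ref{p:barrier}, $\min\{w_i,1\}\le CN\nu_i$, where $\nu_i$ has mass $m(K_i^s,M)$ and is supported in $4B^i$. For small $\vartheta$ it follows that
\[
w_i<1\ \text{ outside }5B^i,\qquad\fint_{B_r}\sum_i\min\{w_i,1\}\le C\vartheta<1 .
\]
So there is $x\in B_r$ with $\sum w_i(x)<1$. This point lies in none of the sets $K_i^s$.

Let $w_\infty$ solve $kLw_\infty=f(w_\infty)$ in $B_R$ with boundary value $M$. By Lemma \ref{l:KO}(b), $w_\infty\le C_R$ in $B_{R/2}$, with $C_R$ independent of $M$. At each point at most $k_0+1$ of the terms $f_*(w_i)$ are nonzero. Hence $w=w_\infty+\sum w_i$ satisfies $Lw\le f(w)$ in $B_R$. The set $B_R\setminus\bigcup K_i^s$ is relatively compact in $\Omega$, so $u\le w$ there for large $M$. Thus $u(x)\le C_R+1$. Since $r$ is arbitrary, $\liminf_{x\to0}u(x)<\infty$.

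\emph{Construction of a solution.} For large $\xi$, the operator $-\LL+\xi$ is coercive in a ball containing $\overline\Omega$. So there is a continuous $\Phi>0$ with $\LL[\Phi]=\xi\Phi$ near $\overline\Omega$. Condition \eqref{KO} implies $f(t)/t\to\infty$, and hence $M\Phi$ is a supersolution of \eqref{eq} for large $M$.

Let $\Omega_j\Subset\Omega$ be smooth open sets which increase to $\Omega$. Monotone iteration gives functions $0\le u_{j,M}\le M\Phi$ which solve \eqref{eq} in $\Omega_j$ and equal $M\Phi$ outside $\Omega_j$. By Lemmas \ref{l:KO}(b) and \ref{l:conj}, they satisfy interior bounds independent of $j$ and $M$. We let $M\to\infty$ and then $j\to\infty$ along subsequences, and obtain a solution $u$ in $\Omega$.

\emph{Sufficiency.} Assume \eqref{wiener}. By Lemma \ref{l:conj}, $v=u_{j,M}/\varphi$ satisfies $Lv\le f(v)$ in $\Omega_j\cap B_R$, for some $R>0$. Put $I(r)=\inf_{B_r}v$, fix $T>0$, and set
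\[
\tau(r)=\min\{c,\tfrac12\mathfrak c(r)r^{2-n}\}
\]
with a small $c$. We claim that there are $k>1$ and $c_4,C_T>0$, independent of $r,j,M$, such that
\begin{equation}\label{step}
I(kr)\le T\quad\Longrightarrow\quad I(r)\ge I(kr)+c_4\tau(r)-C_Tr^2,
\end{equation}
provided $kr\le R$ and $M\ge M(j,r,T)$.

Let $K=\overline B_r\setminus\Omega$, and take $s<r$ so small that $K^s\cap\overline\Omega_j=\emptyset$. By \eqref{limit} and continuity, there is $M_1$ with $m(K^s,M_1)=\tau(r)r^{n-2}$. The function $w=\frac12u[L/2,K^s,M_1]$ solves $Lw=f_*(2w)$ outside $K^s$. By Proposition \ref{p:barrier}, for suitable $c_4$ and $k$,
\[
w\ge2c_4\tau(r)\ \text{ in }B_r,\qquad w\le c_4\tau(r)\ \text{ on }\partial B_{kr}.
\]
Observe that
\begin{equation}\label{split}
f(T+t)\le f(2T+1)+f_*(2t)\qquad\text{for }t,T\ge0 .
\end{equation}
Therefore, if $I(kr)\le T$, the function
\[
I(kr)+w-c_4\tau(r)-f(2T+1)\,G\one_{B_{kr}}
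\]
is a subsolution of $Lv=f(v)$ in $\Omega_j\cap B_{kr}$. It lies below $v$ on $\partial B_{kr}$ and, for large $M$, on $B_{kr}\setminus\Omega_j$. So it lies below $v$ in $B_{kr}$, and \eqref{step} follows.

Take $r_i=k^{-i}R$. By \eqref{wiener}, $\sum\tau(r_i)=\infty$, while $\sum r_i^2<\infty$. So \eqref{step} gives an index $i$, independent of $j$, such that $I(r_i)>T$ for every $j$ and all large $M$. In the limit, $u\ge T\varphi$ in $\Omega\cap B_{r_i}$. Since $T$ is arbitrary, $u(x)\to\infty$ as $x\to0$.
\end{proof}

\subsection{Removable sets}

\begin{proof}[Proof of Theorem \ref{t:rem}]
Suppose $\CC(K)=0$. Then $\min\{U_K^\Delta,1\}$ is a limit of potentials whose masses tend to zero, so $U_K^\Delta=0$. By Theorem \ref{t:lsw}, $U_K^L=0$ for every $L$.

Let $u$ be a solution in $O\setminus K$. Near a point of $O$ we may assume $Lu\ge f(u)$. The comparison in the proof of necessity, with $k=2$ and the single set $K$, gives $u\le C_R+U_K^{2L}=C_R$ in a smaller ball. So $u$ is locally bounded in $O$. Since $\cp K\le\CC(K)=0$, the usual cutoff argument shows that $u$ extends to a solution in $O$.

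Conversely, suppose $\CC(K)>0$. If $\cp K>0$, Kellogg's theorem gives a point of $\partial K$ at which $W_K=\infty$. Let $B$ be an open ball containing $K$. Since $\CC\ge\cp$, Theorem \ref{t:wiener} provides a solution in $B\setminus K$ which blows up at that point.

If $\cp K=0$, the semiadditivity in Theorem \ref{t:lsw} gives a ball $B$ as in Lemma \ref{l:conj} such that $K_1=K\cap\frac12\overline B$ has $\CC(K_1)>0$. Normalize $\varphi,\psi\le1$. By Theorem \ref{t:lsw}, $w=\frac12U_{K_1}^{L/2}$ is not zero. It is unbounded near $K_1$, since otherwise it would extend to a nonzero $L$-subsolution in $\R^n$ which vanishes at infinity. By \eqref{split} with $T=0$, the function $w-f(1)G\one_B$ is a subsolution of $Lv=f(v)$ in $B\setminus K_1$. Let $u$ be the solution constructed above for $\Omega=B\setminus K_1$. Comparison with $u_{j,M}/\varphi$ shows that $u/\varphi$ dominates this subsolution. So $u$ is unbounded near $K_1$, and $K$ is not removable.
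\end{proof}

\begin{corollary}\label{c:ode}
Let $0\le d\le n-3$, and let $K$ be a compact subset, with nonempty relative interior, of a $d$-dimensional Lipschitz graph. Then $K$ is removable for \eqref{eq} if and only if the equation
\[
y''+\frac{n-d-1}{r}\,y'=f(y)
\]
has no nonnegative solution on an interval $(0,r_0)$ which is unbounded as $r\to0$.
\end{corollary}

\begin{proof}
By Theorems \ref{t:rem} and \ref{t:lsw}, we may assume that $\LL=\Delta$ and $K\subset\{x''=0\}$, where $x=(x',x'')\in\R^d\times\R^{n-d}$. An unbounded $y$ gives the singular solution $y(|x''|)$.

Conversely, let $\CC(K)>0$. As in the last proof, $\frac12U_K^{\Delta/2}+f(1)(|x''|^2-1)$ is a subsolution in $\{0<|x''|<1\}$ which is unbounded near $K$. The largest solution in this set dominates it, and depends only on $|x''|$ by invariance.
\end{proof}

\subsection{Why measures do not suffice}\label{s:ex}

Let $n=3$. We construct an $f$ which satisfies \eqref{KO} and $\int^\infty f(t)t^{-4}dt=\infty$, but for which $\CC(\{0\})>0$. The divergence of the integral means that $f(N\mu)\notin L^1_{\rm loc}$ for every nonzero measure $\mu$ supported at the origin. Compare \cite{VV}, where isolated singularities are studied for general $f$.

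We define a continuous nondecreasing function $h$ on $[1,\infty)$, with $h(1)=1$, together with the solution of
\[
y''=s^{-4}h(s),\qquad y(1)=y'(1)=1 .
\]
On $[2^k,2^{k+1}]$, let $h$ rise linearly to a value $h_k$ on an initial subinterval of length at most $1/2$, and then stay constant. First choose $h_k\ge y(2^k)^3$ so large that $y'(2^{k+1})\ge2y'(2^k)$ for any such subinterval. Then choose the subinterval so short that $y\le2y(2^k)$ on it.

Set $f(y(s))=h(s)$, and $f(t)=t$ on $[0,1]$. Then $u(x)=y(1/|x|)$ solves $\Delta u=f(u)$ in $B_1\setminus\{0\}$ and blows up at the origin. So $\CC(\{0\})>0$ by Theorem \ref{t:rem}, once \eqref{KO} is verified.

With $t_k=y(2^k)\to\infty$ we have $f(2t_k)\ge t_k^3$, and hence $\int^\infty f(t)t^{-4}dt=\infty$. Finally, for $s\ge4$,
\[
F(y(s))\ge\int_{s/4}^s\sigma^4y''y'\,d\sigma\ge cs^4y'(s)^2 .
\]
Therefore $\int^\infty F^{-1/2}dt\le C\int^\infty s^{-2}ds<\infty$, which is \eqref{KO}.

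\end{document}
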